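\documentclass{article}
\usepackage{amssymb,amsfonts,amsmath,geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}

\begin{document}

\title{Differential Equations Driven by Gaussian Signals:\\
Spontaneous Stochasticity and Anomalous Dissipation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study differential equations on the torus driven by independent Gaussian
signals along the divergence-free Fourier modes, with spatial regularity
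$\alpha$. The densities of the $n$-point motions are shown to be bounded
uniformly in the molecular diffusivity. Anomalous dissipation and a Richardson
lower bound for the separation of particles follow, as they do in Kraichnan's
white-in-time model. The results cover fractional Brownian signals with Hurst
parameter $H\in(1/4,1)\setminus\{1/2\}$ for $\alpha$ up to $1/(2H)$, stationary
H\"older continuous velocity fields for $\alpha$ up to $1/2$, and, in dimension
at least three, the Gaussian velocity field with Kolmogorov's scaling.
\end{abstract}

\section{Introduction}

Let $X^1,X^2,\ldots$ be independent, continuous, centered Gaussian processes.
When there are finitely many of them and their covariances have finite
two-dimensional $\rho$-variation for some $\rho<2$, Friz and Victoir
\cite{FV07} lift them to a geometric rough path. For smooth vector fields,
Lyons' theory \cite{Ly} then attaches a flow of diffeomorphisms to
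$dY=\sum V_i(Y)\,dX^i$, and this flow is stable under small perturbations of
the equation.

For Brownian signals one also knows what lies beyond this picture. Suppose that
infinitely many components add up to an incompressible field which is less than
Lipschitz in space. Two particles released at the same point then move apart,
however small the noise that distinguishes them, and a transported scalar loses
energy, however small its diffusivity. These effects, \textit{spontaneous
stochasticity} and \textit{anomalous dissipation}, are the main features of
Kraichnan's model of turbulent transport \cite{Kr}. Their proofs rest on the
independence of increments. We establish both for Gaussian signals with memory,
including velocity fields which are continuous functions of space and time.

Let $\T^d=(\mathbb{R}/2\pi\mathbb{Z})^d$, $d\geq2$, carry its normalized
Lebesgue measure. Fix $\alpha,\sigma>0$ and let $(V_i)$ enumerate the
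divergence-free vector fields
\begin{equation*}
\sigma|k|^{-d/2-\alpha}\,e\cos(k\cdot x),\qquad
\sigma|k|^{-d/2-\alpha}\,e\sin(k\cdot x).
\end{equation*}
Here $k$ runs through $\mathbb{Z}^d\setminus\{0\}$ modulo sign and $e$ through
an orthonormal basis of $k^\perp$. We write $k_i$ for the wave vector of $V_i$.
A series in the $V_i$ with independent standard Gaussian coefficients has
H\"older regularity just below $\alpha$. We consider
\begin{equation}
dY_t=b(t,Y_t)\,dt+\sum_{|k_i|\leq\Lambda}V_i(Y_t)\,dX^i_t+\sqrt{2\kappa}\,dW_t,
\label{RDE}
\end{equation}
where $b$ is smooth, bounded and divergence-free, $W$ is a Brownian motion
independent of $X$, and $\Lambda$ is a cutoff. This is a rough differential
equation driven by the natural lift of $(X,W)$. The signals start at zero and
are of one of three types.

\begin{enumerate}
\item[(I)] \textit{Rough signals.} Let $1/4<H<1/2$. The covariance $R_i$ of
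$X^i$ has locally finite $\rho$-variation for some $\rho<2$, and $R_i-R^H$ is
non-negative definite, where $R^H$ is the covariance of fractional Brownian
motion with Hurst parameter $H$. The basic example is $R_i=R^H$.

\item[(II)] \textit{Young signals.} The $X^i$ are fractional Brownian motions
with $1/2<H<1$.

\item[(III)] \textit{Continuous velocities.} The derivative $\dot X^i$ is
stationary with covariance $\exp(-|k_i|^z|t-s|)$, where $0<z<2$.
\end{enumerate}

The relevant exponent is
\begin{equation*}
\beta=\frac{1}{2H}-\alpha\ \ \text{in cases (I), (II)},\qquad
\beta=\frac{\min(z,2-z)}{2}-\alpha\ \ \text{in case (III)}.
\end{equation*}
It has a simple heuristic meaning for fractional signals. The large scales
sweep two particles at distance $r$ across an eddy of size $r$ in time
$r^{1/H}$, during which their distance changes by $r^{1+\alpha}$. If successive
changes are uncorrelated, doubling the distance takes $r^{-2\alpha}$ crossings,
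hence a time $r^{2\beta}$. These times are summable over dyadic $r\leq1$
exactly when $\beta>0$.

The \textit{$n$-point motion} $(Y^1,\ldots,Y^n)$ consists of $n$ solutions of
(\ref{RDE}) with the same $X$ and independent Brownian motions. Our main
results read as follows.

\begin{theorem}\label{Main}
Assume (I), (II) or (III), and $0<\beta<1$. Put $\nu=1/2$ in case (II) and
$\nu=1$ otherwise. For each $n\geq1$ there are $c,C>0$, depending only on
$n,d,\alpha,\sigma,|b|_\infty$ and $H$ or $z$, with the following property. Let
$\kappa\in(0,1]$ and $\kappa\Lambda^{2-2\beta}\geq1$. Then for all $t>0$ and
all starting points, equal or not, the law of $(Y^1_t,\ldots,Y^n_t)$ has a
density $p^{(n)}_t$ with
\begin{equation}
|p^{(n)}_t-1|_\infty\leq C\,t^{-nd/(2\beta)}\exp(-c\,t^\nu). \label{MainBound}
\end{equation}
In case (III) one may take $\Lambda=\infty$ and any bounded measurable
divergence-free $b$.
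\end{theorem}

The condition on $\Lambda$ says that the velocity field is resolved down to the
scale at which molecular diffusion takes over. Kolmogorov's scaling, with
energy spectrum $|k|^{-5/3}$ and correlation time $|k|^{-2/3}$, is case (III)
with $\alpha=1/3$ and $z=2/3$. It lies on the line $\beta=0$ and needs a
further argument.

\begin{theorem}\label{K41}
Let $d\geq3$ and consider case (III) with $z=2\alpha<1$, $b=0$ and
$\Lambda=\infty$. Then (\ref{MainBound}) holds uniformly in $\kappa\in(0,1]$,
with $\nu=1$ and with $\beta$ replaced by some $\beta'=\beta'(\alpha)>0$.
\end{theorem}

Write $p_t(x,y)$ for the density of $Y_t$, started at $x$, conditionally on
$X$. The \textit{passive scalar} with initial datum $\theta_0$ is
\begin{equation*}
\theta_t(y)=\int\theta_0(x)\,p_t(x,y)\,dx .
\end{equation*}
For a bounded velocity field $u=b+\sum V_i\dot X^i$ this is the solution of
$\partial_t\theta+u\cdot\nabla\theta=\kappa\Delta\theta$, and
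$\|\theta_0\|_{L^2}^2-\|\theta_t\|_{L^2}^2=2\kappa\int_0^t\|\nabla\theta_s\|_{L^2}^2ds$.

\begin{corollary}\label{Cor}
In the setting of Theorem \ref{Main}, or of Theorem \ref{K41} with $\beta'$ for
$\beta$, the following hold with constants independent of $\kappa$ and
$\Lambda$.\newline
(i) (Smoothing) For every $x$ the conditional density exists, and
$\E\|p_t(x,\cdot)\|_{L^n}^n\leq1+Ct^{-nd/(2\beta)}$ for every $n\geq2$.\newline
(ii) (Total dissipation) With the supremum over all $\theta_0$ of mean zero and
unit $L^2$-norm,
\begin{equation*}
\E\sup_{\theta_0}\|\theta_t\|_{L^2}^2\leq C\,t^{-d/\beta}\exp(-c\,t^\nu).
\end{equation*}
(iii) (Immediate dissipation) Fix $t>0$ and a sequence of admissible pairs
$(\kappa,\Lambda)$ with $\kappa\to0$. Almost surely there is a subsequence
along which $\liminf\,(\|\theta_0\|_{L^2}^2-\|\theta_t\|_{L^2}^2)>0$ for every
continuous non-constant $\theta_0$.\newline
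(iv) (Richardson bound) If $Y^1_0=Y^2_0$ is uniformly distributed and
independent of the noises, then
\begin{equation*}
\mathbb{P}\big(|Y^1_t-Y^2_t|\leq r\,t^{1/(2\beta)}\big)\leq Cr^{d/2}
\qquad\text{for all }r>0,\ 0<t\leq1.
\end{equation*}
(v) (Non-uniqueness) In case (III) with $\Lambda=\infty$ and $b$ continuous,
fix $x$ and $t>0$. Almost surely, the values at time $t$ of the solutions of
$\dot y=u(s,y)$, $y_0=x$, fill a set of positive Lebesgue measure.
\end{corollary}

Two consequences deserve mention. In case (I) the range of $\alpha$ extends
beyond $1$, so anomalous dissipation occurs for fields which are continuously
differentiable in space. In case (III) the background $b$ and the amplitude
$\sigma$ are arbitrary. Every bounded incompressible flow therefore becomes
anomalously dissipative after an arbitrarily small H\"older perturbation; see
Remark \ref{Prevalence}.

For Brownian signals, the separation of coincident particles was identified by
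Bernard, Gaw\c{e}dzki and Kupiainen \cite{BGK}, and the limiting kernels were
constructed by Le Jan and Raimond \cite{LR}. Hakulinen \cite{Ha} proved heat
kernel bounds for the $n$-point generators, of which Theorem \ref{Main} is the
counterpart. Recent treatments are \cite{Ro,GGM}. These works use closed
equations for the correlation functions, which are lost when the signal has
memory. Indeed, Rowan \cite{Ro} exhibits time-correlated variants without
anomalous dissipation.

The ensembles (III) and the role of sweeping were discussed, largely
heuristically, by Chaves et al.\ \cite{CGHKV}. Their white-noise limit is
treated in \cite{Fa}, and fractional transport noise is derived from
multi-scale fluid models in \cite{LS,LT}. Anomalous dissipation is known for
velocity fields built for the purpose, see \cite{DEIJ,CCS,AV,HPZZ}. Anomalous
regularization by time-independent, distribution-valued random drifts is
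obtained in a perturbative regime in \cite{ABK}. We know of no earlier proof of
anomalous dissipation for a stationary Gaussian velocity field which is
continuous in space and time, or for fractional Brownian signals with
$H\neq1/2$.

In the opposite direction, rough path theory gives a flow for vector fields of
regularity above $1/H$. For $H>1/2$, Matsuda and Mayorcas \cite{MM} prove
pathwise uniqueness for finitely many elliptic vector fields of regularity
above $1/(2H)$. This suggests that the bound $\alpha<1/(2H)$ is optimal, but we
do not prove a converse. Nor do we prove that the limit $\kappa\to0$ is unique,
or an upper bound matching (iv), and the exponent $\beta'$ is not meant to be
sharp.

The proof isolates Ornstein--Uhlenbeck components of the signal, as in
\cite{CC}, and studies the joint density of the particles and the present state
of these components. Its $L^2$-norm decreases whatever the rest of the signal
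does. The main point is that the dissipated norm controls a positive amount of
spatial regularity, uniformly in $\kappa$ and up to the diagonals. For rough
signals this comes from a commutator, in the spirit of H\"ormander \cite{Ho}.
For the others it comes from a transfer of regularity of the kind known in
kinetic theory \cite{Bo,DMS}. An iteration going back to Nash \cite{Na} then
concludes.

\subsection{Notations}

A vector field $U$ on $\T^d$ acts on functions of
$x=(x_1,\ldots,x_n)\in\T^{nd}$ as the operator
$U=U\cdot\nabla=\sum_lU(x_l)\cdot\nabla_l$. This action respects Lie brackets.
We write $\pi_k$ for the orthogonal projection onto $k^\perp$.

The letter $L$ denotes a power of two, $L\geq1$. The projection $P_L$ keeps the
frequencies $\xi\in\mathbb{Z}^{nd}$ with $L\leq|\xi|<2L$. The projections
$P_{<L}$ and $P_{\geq L}$ keep those with $|\xi|<L$ and $|\xi|\geq L$, and
\begin{equation*}
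\tilde P_N=P_{N/2}+P_N+P_{2N}+P_{4N}.
\end{equation*}

We use finite families $g=(g_\iota)$ of independent standard Gaussian
variables, with law $\gamma$. We put $\partial_\iota=\partial/\partial g_\iota$
and $\partial_\iota^*=g_\iota-\partial_\iota$. The symbols $\|\cdot\|$ and
$\langle\cdot,\cdot\rangle$ refer to $L^2(dx\otimes\gamma)$. An \textit{OU
process of rate $\lambda$} is a stationary centered Gaussian process with
covariance $e^{-\lambda|t-s|}$. Constants $c,C$ may change from line to line
and depend only on the parameters listed in Theorem \ref{Main}. The facts
(R1)--(R4) and (A1)--(A6) used below are stated in the appendices.

\section{Ornstein--Uhlenbeck Components of a Gaussian Signal}

Fix $\kappa>0$, a finite $\Lambda$, a horizon $T$ and a parameter
$\tau\in(0,1]$. We approximate (\ref{RDE}) by equations driven by finitely many
independent OU processes $g_\iota$ of rates $\lambda_\iota$, and by a
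\textit{frozen field} $a_t$. The frozen field is independent of $g$ and $W$,
piecewise continuous in time, and smooth and divergence-free in space. Each
$g_\iota$ comes with a multiple $U_\iota$ of some $V_i$, whose wave vector we
call $k_\iota$.

\subsection{Rough Signals}

\begin{lemma}\label{RoughApprox}
In case (I), the $n$-point motion on $[0,T]$ is a limit in law of $n$-point
motions of Stratonovich equations
\begin{equation}
dY=a_t(Y)\,dt+\sum_\iota U_\iota(Y)\circ dg_\iota+\sqrt{2\kappa}\,dW. \label{Strat}
\end{equation}
Here $\iota=(i,j)$ with $|k_i|\leq\Lambda$ and $1\leq2^j\leq2\Lambda^{1/H}$,
the rate is $\lambda_\iota=2^j$, and $U_\iota=c_H2^{-jH}V_i$ for a constant
$c_H>0$.
\end{lemma}

\begin{proof}
An OU process of rate $\lambda$ has spectral density
$\lambda/(\pi(\lambda^2+\xi^2))$. The spectral density of fractional Brownian
motion is a multiple of $|\xi|^{-1-2H}$. Since $H<1/2$,
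\begin{equation*}
\sum_{j\geq0}\frac{2^{j(1-2H)}}{4^j+\xi^2}\leq C|\xi|^{-1-2H}.
\end{equation*}
For small $c_H$, the covariance of
$\eta^i_t=c_H\sum_j2^{-jH}(g_{i,j}(t)-g_{i,j}(0))$ is therefore dominated by
$R^H$, hence by $R_i$. We may thus write $X=\hat X+\eta$ in law, with $\hat X$
continuous, Gaussian and independent of $g$. The covariance of $\eta$ has
finite $1$-variation, so that of $\hat X$ has finite $\rho$-variation.

Let $\hat X^D$ be a piecewise linear approximation of $\hat X$. By (R1), (R2)
and (R4), the solutions driven by $\hat X^D+\eta$ converge to those driven by
$X$ as the mesh tends to zero. Given $\hat X$, the process $\hat X^D+\eta$ is a
semimartingale. The equation it drives is (\ref{Strat}), with
$a_t=b+\sum V_i\,d\hat X^{D,i}/dt$.
\end{proof}

In this case we set $B=1$. No bound on $a_t$ will be needed.

\subsection{Young Signals and Continuous Velocities}

In case (III) we use the convention $H=1$. Equation (\ref{RDE}) then already
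has the form
\begin{equation}
dY=\Big(b(t,Y)+\sum_\iota g_\iota(t)U_\iota(Y)\Big)dt+\sqrt{2\kappa}\,dW, \label{ODE}
\end{equation}
with $U_i=V_i$ and $\lambda_i=|k_i|^z$.

In case (II) the covariance of $\dot X^i$ is
\begin{equation*}
H(2H-1)|t-s|^{2H-2}=\int_0^\infty e^{-\lambda|t-s|}\mu(d\lambda),\qquad
\mu(d\lambda)=c\,\lambda^{1-2H}d\lambda .
\end{equation*}
Restrict $\mu$ to $[2^{-m},2^m)$, cut each dyadic interval into $m$ equal
pieces, and move the mass of each piece to its left endpoint. Call the result
$\mu_m$. Replacing $\mu$ by $\mu_m$ gives an equation of the form (\ref{ODE}),
with one index $\iota=(i,\lambda)$ for each atom and
$U_\iota=\mu_m(\{\lambda\})^{1/2}V_i$. The covariances of the new signals
converge pointwise. Their densities are bounded by $C|t-s|^{2H-2}$, which is
integrable. By (R3) and (R4) the $n$-point motions converge in law. We always
take $m$ large in terms of $\Lambda$.

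In both cases, for every $\lambda\geq1$,
\begin{equation}
\sum_{\lambda_\iota<\lambda}|U_\iota|_\infty^2\leq C\lambda^{2-2H},\qquad
\sum_{\lambda_\iota\geq\lambda}\frac{|U_\iota|_\infty^2}{\lambda_\iota}\leq C\lambda^{1-2H}.
\label{Upper}
\end{equation}
We now freeze the slowest modes. Put
\begin{equation*}
a_t=b(t,\cdot)+\sum_{\lambda_\iota<1/\tau}g_\iota(t)U_\iota,\qquad
B=1+\tau^{1-H}\sup_{t\leq T}|a_t|_\infty .
\end{equation*}
From now on $g$ denotes only the modes with $\lambda_\iota\geq1/\tau$. The
Gaussian field $\tau^{1-H}(a-b)(\tau t,x)$ has bounded variance, and its
increments have variance at most $C(|t-s|+|x-y|^\alpha)$. By (A5) and a union
bound,
\begin{equation}
\mathbb{P}(B>r)\leq C(1+T/\tau)\,e^{-cr^2}. \label{Btail}
\end{equation}

\subsection{The Fokker--Planck Equation}

Condition on the frozen field. The $n$-point motion, together with $g$, is then
a diffusion with generator
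\begin{equation}
\mathcal{L}_t=-\sum_\iota\lambda_\iota D_\iota^*D_\iota+\kappa\Delta+\mathcal{A}_t,
\label{Gen}
\end{equation}
where
\begin{eqnarray*}
D_\iota=\partial_\iota+U_\iota,&&\mathcal{A}_t=a_t\cdot\nabla\qquad\text{in case (I)},\\
D_\iota=\partial_\iota,&&\mathcal{A}_t=a_t\cdot\nabla+\textstyle\sum_\iota g_\iota U_\iota
\qquad\text{in cases (II), (III)}.
\end{eqnarray*}
The operator $\mathcal{A}_t$ is skew-symmetric. The form (\ref{Gen}) is
preserved under taking adjoints and under reversing time on $[0,T]$, up to
signs which play no role below.

By a \textit{solution} we mean the solution $F$ of $\partial_tF=\mathcal{L}_tF$,
for any of these operators, with a smooth initial datum depending only on $x$.
By its probabilistic representation, $F$ is smooth in $(x,g)$, with derivatives
growing at most exponentially in $|g|$. This justifies all integrations by
parts below. In particular,
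\begin{equation}
\frac{d}{dt}\|F_t\|^2=-2\cE,\qquad
\cE=\sum_\iota\lambda_\iota\|D_\iota F_t\|^2+\kappa\|\nabla F_t\|^2, \label{Energy}
\end{equation}
and hence
\begin{equation}
\int_s^t\cE\,dr\leq\|F_s\|^2,\qquad
\int_s^t\sqrt{\cE}\,\|F_r\|\,dr\leq\sqrt{t-s}\,\|F_s\|^2. \label{Energy2}
\end{equation}

If $F_0$ is a probability density, then so is $F_t(\cdot,g)$ for every $g$.
Indeed, $F_t\geq0$, and $\int F_t\,dx$ solves the Ornstein--Uhlenbeck equation
with datum $1$. For smooth probability densities $f,h$ on $\T^{nd}$, duality
gives
\begin{equation}
\int f(x)\,\E_x\big[h(Y^1_T,\ldots,Y^n_T)\,\big|\,a\big]\,dx-1
=\langle F_{T/2}-1,\tilde F_{T/2}-1\rangle. \label{Duality}
\end{equation}
Here $F$ is the forward solution from $f$, and $\tilde F$ is the time-reversed
backward solution from $h$.

\section{Uniform Estimates for the Fokker--Planck Equation}

\subsection{Shells}

Noise at a frequency much higher than $L$ moves the particles almost
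independently, as far as functions of frequency $L$ can tell. This is what
removes the degeneracy on the diagonals.

\begin{definition}
A finite family $(Z_j)$ of divergence-free fields on $\T^d$ is a
\textit{shell} of frequency $N$ and size $w$ if their frequencies lie in
$N/2\leq|k|\leq3N$ and $\sum_jZ_j(x)\otimes Z_j(y)=\Sigma(x-y)$, where
\begin{equation*}
\Sigma(0)\geq c_0w^2I,\qquad|\hat\Sigma(k)|\leq C_0w^2N^{-d}.
\end{equation*}
We then write $\cK=-\sum_jZ_j^2$, an operator on $\T^{nd}$.
\end{definition}

For any shell and any $f$ we have $\sum_j\|Z_jf\|^2\leq Cw^2\|\nabla f\|^2$.

\begin{example}\label{Shells}
For large $N$, the following are shells, with $c_0,C_0$ independent of $N$.

(a) The fields $V_i$ with $N\leq|k_i|<2N$, of size $N^{-\alpha}$. Here
$\Sigma(x)=\sigma^2\sum_k|k|^{-d-2\alpha}\pi_k\cos(k\cdot x)$.

(b) The brackets $[V_j,V_i]$ with $|k_j|=1$ and $N\leq|k_i|<2N$, of size
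$N^{1-\alpha}$. Their kernel is the covariance of the bracket of two
independent homogeneous Gaussian fields, so it depends only on $x-y$. Each
bracket has size $O(N^{1-\alpha-d/2})$ and frequencies $\pm k_i\pm k_j$, which
gives the upper bound. For the lower bound, note that
$\sum_jV_j\otimes V_j=\sigma^2(d-1)I$. Hence, for $\zeta\in\mathbb{R}^d$,
\begin{equation*}
\sum_{i,j}|\zeta\cdot(V_j\cdot\nabla)V_i|^2
=\sigma^4(d-1)\sum_k|k|^{2-d-2\alpha}|\pi_k\zeta|^2\geq cN^{2-2\alpha}|\zeta|^2,
\end{equation*}
while $\sum_{i,j}|(V_i\cdot\nabla)V_j|^2\leq CN^{-2\alpha}$.
\end{example}

\begin{lemma}\label{Coercive}
If $A$ is a large enough power of two, depending only on $n,d,c_0,C_0$, then
every shell of frequency $N=AL$ satisfies
\begin{equation*}
\|P_Lf\|^2\leq\frac{2}{c_0w^2L^2}\,\langle f,\cK P_Lf\rangle+\frac18\|\tilde P_Nf\|^2 .
\end{equation*}
\end{lemma}

\begin{proof}
Since $\sum_j(Z_j\cdot\nabla)Z_j=\nabla\cdot\sum_jZ_j\otimes Z_j=0$, we have
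\begin{equation*}
\cK\varphi=-\sum_{l,l'}\Sigma(x_l-x_{l'}):\nabla_l\nabla_{l'}\varphi .
\end{equation*}
Take $\varphi=P_Lf$. The terms with $l=l'$ have constant coefficients and
contribute at least $c_0w^2L^2\|\varphi\|^2$ to $\langle f,\cK\varphi\rangle$.

For the other terms we use the following bound. If $h$ has frequencies at most
$4L$ and $l\neq l'$, then
\begin{equation}
\|G(x_l,x_{l'})\,h\|\leq CL^{d/2}\sup_y\|G(\cdot,y)\|_{L^2(\T^d)}\,\|h\|. \label{Cross}
\end{equation}
It follows from $\sup_{x_l}|h|^2\leq CL^d\int|h|^2dx_l$. As
$\|\Sigma\|_{L^2}\leq Cw^2N^{-d/2}$, each term with $l\neq l'$ has norm at most
$Cw^2L^2A^{-d/2}\|\varphi\|$. If $A\geq16$, its frequencies lie in
$[N/2,8N)$. Therefore
\begin{equation*}
\langle f,\cK\varphi\rangle\geq
w^2L^2\big(c_0\|\varphi\|^2-CA^{-d/2}\|\varphi\|\,\|\tilde P_Nf\|\big),
\end{equation*}
and Young's inequality concludes.
\end{proof}

We fix $A$ so large that the lemma applies to the shells used below, whose
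constants $c_0,C_0$ do not depend on $A$. Constants may now depend on $A$.

\subsection{The Estimate at a Single Scale}

\begin{proposition}\label{Single}
Let $0\leq\beta<1$ and $\kappa\Lambda^{2-2\beta}\geq1$. Let $F$ be a solution,
let $\tau L^{2\beta}\geq1$, and put $N=AL$. Then, for $0\leq s<t\leq T$,
\begin{equation*}
\int_s^t\|P_LF_r\|^2dr\leq\frac18\int_s^t\|\tilde P_NF_r\|^2dr
+CBL^{-\beta}\sqrt{\tau+t-s}\;\|F_s\|^2 .
\end{equation*}
\end{proposition}

\begin{proof}
We shall use repeatedly that $L^{-2\beta}\leq L^{-\beta}\sqrt\tau$.

\underline{Step 1: viscous scales.} If $\kappa L^2\geq(2A)^{-2}L^{2\beta}$,
then $\|P_LF\|^2\leq\cE/(\kappa L^2)\leq CL^{-2\beta}\cE$, and (\ref{Energy2})
gives the claim. From now on we assume the opposite inequality. Then
$\kappa L^2\leq L^{2\beta}$ and, since $\kappa\Lambda^{2-2\beta}\geq1$, also
$2N\leq\Lambda$.

\underline{Step 2: rough signals.} Let $\lambda$ be the power of two in
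$[N^{1/H},2N^{1/H})$. Among the modes of rate $\lambda$, let $S_0$ be those
with $|k_\iota|=1$ and $S_1$ those with $N\leq|k_\iota|<2N$. Put
$S=S_0\cup S_1$. Then
\begin{equation}
\sum_{\iota\in S}|U_\iota|_\infty^2\leq CL^{-2},\qquad
\sum_{\iota\in S}\|D_\iota F\|^2\leq\cE/\lambda. \label{Small}
\end{equation}
For $\jmath\in S_0$ and $\iota\in S_1$ put
$Z_{\jmath\iota}=[U_\jmath,U_\iota]=[D_\jmath,D_\iota]$. By Example
\ref{Shells}(b), these fields form a shell of size $w=N^{-1-\alpha}$. With
$\varphi=P_LF$ and $\psi_{\jmath\iota}=Z_{\jmath\iota}\varphi$,
\begin{equation}
\langle F,\cK\varphi\rangle=\sum_{\jmath,\iota}\langle Z_{\jmath\iota}F,\psi_{\jmath\iota}\rangle
=\sum_\iota\Big\langle D_\iota F,\sum_\jmath D_\jmath^*\psi_{\jmath\iota}\Big\rangle
-\sum_\jmath\Big\langle D_\jmath F,\sum_\iota D_\iota^*\psi_{\jmath\iota}\Big\rangle .
\label{Comm}
\end{equation}
Recall that $D_\iota^*=\partial_\iota^*-U_\iota$. By (A2) and (\ref{Small}),
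any functions $\chi_\iota$ with frequencies at most $CL$ satisfy
\begin{equation*}
\Big\|\sum_{\iota\in S}D_\iota^*\chi_\iota\Big\|^2
\leq C\sum_{\iota\in S}\|\chi_\iota\|^2+C\sum_{\iota,\iota'\in S}\|\partial_{\iota'}\chi_\iota\|^2 .
\end{equation*}
Moreover, $\partial_\iota\varphi=P_LD_\iota F-P_L\nabla\cdot(U_\iota F)$, so
that
\begin{equation*}
\sum_{\iota\in S}\|\partial_\iota\varphi\|^2\leq2\cE/\lambda+C\|F\|^2 .
\end{equation*}
Applying Cauchy--Schwarz in (\ref{Comm}) now gives
\begin{equation*}
\langle F,\cK\varphi\rangle\leq C\sqrt{\cE/\lambda}\;wL\,\big(\|F\|+\sqrt{\cE/\lambda}\big).
\end{equation*}
We have $wL\sqrt\lambda\geq cL^\beta$ and $\sqrt\lambda\geq L^\beta$. Lemma
\ref{Coercive} therefore yields
\begin{equation*}
\|P_LF\|^2\leq\tfrac18\|\tilde P_NF\|^2+CL^{-\beta}\sqrt{\cE}\,\|F\|+CL^{-2\beta}\cE .
\end{equation*}
It remains to integrate in time, using (\ref{Energy2}).

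\underline{Step 3: a functional for cases (II) and (III).} Put
$\lambda=N^{1/H}$ in case (II) and $\lambda=N^z$ in case (III). Put also
$K=\lambda^{1-H}$ and $w=KN^{-\alpha}$. The definition of $\beta$ gives
\begin{equation}
\lambda\geq L^{2\beta}\geq\frac1\tau,\qquad
\frac{1}{wL}\leq CL^{-2\beta},\qquad
\frac{\lambda+KL}{wL\sqrt\lambda}\leq CL^{-\beta}. \label{Exponents}
\end{equation}
Call a mode \textit{fast} if $\lambda_\iota\geq\lambda$ and \textit{slow}
otherwise. Let $\Pi$ integrate out the fast variables and put $\bar F=\Pi F$.
By (A1),
\begin{equation}
\|F-\bar F\|^2\leq\cE/\lambda. \label{Poincare}
\end{equation}
Let $S$ be the set of modes with $N\leq|k_\iota|<2N$ and
$\lambda\leq\lambda_\iota<4\lambda$. By Example \ref{Shells}(a), the $U_\iota$
with $\iota\in S$ form a shell of size $w$. Define
\begin{equation*}
\cG=\sum_{\iota\in S}g_\iota U_\iota P_L\Pi,\qquad\Phi(t)=\langle F_t,\cG F_t\rangle .
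\end{equation*}
The operator $\cG$ has norm at most $CwL$, and its range has frequencies at
most $CL$. It commutes with derivatives in the slow variables, and
$\Pi\cG=0$. We claim that
\begin{equation}
\big|\dot\Phi-\langle\bar F,\cK P_L\bar F\rangle\big|
\leq CwL\Big[\cE+\frac{\lambda+KL}{\sqrt\lambda}\sqrt{\cE}\,
\big(B\|F\|+\sqrt{\tau\cE}\big)\Big]. \label{PhiDot}
\end{equation}

Assume this for the moment. We have
$\|P_LF\|^2\leq\|P_L\bar F\|^2+\cE/\lambda$. Lemma \ref{Coercive}, applied to
$\bar F$, and (\ref{Exponents}) give
\begin{equation*}
\|P_LF\|^2\leq\tfrac18\|\tilde P_NF\|^2+\frac{2\dot\Phi}{c_0w^2L^2}
+CL^{-\beta}\big(\sqrt\tau\,\cE+B\sqrt{\cE}\,\|F\|\big).
\end{equation*}
Since $|\Phi|/(w^2L^2)\leq CL^{-2\beta}\|F\|^2$, integration in time proves the
proposition.

\underline{Step 4: proof of (\ref{PhiDot}).} We have
$\dot\Phi=\langle\mathcal{L}F,\cG F\rangle+\langle F,\cG\mathcal{L}F\rangle$,
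and we treat the parts of $\mathcal{L}$ in turn.

(a) \textit{Fast transport,}
$\mathcal{A}_f=\sum_{\text{fast}}g_\iota U_\iota$. For fast $\iota$, the
derivative $\partial_\iota\cG F$ equals $U_\iota P_L\bar F$ if $\iota\in S$ and
vanishes otherwise. Gaussian integration by parts thus gives
\begin{equation*}
\langle\mathcal{A}_fF,\cG F\rangle=-\sum_{\text{fast}}\langle F,g_\iota U_\iota\cG F\rangle
=\langle\bar F,\cK P_L\bar F\rangle-\sum_{\text{fast}}\langle\partial_\iota F,U_\iota\cG F\rangle .
\end{equation*}
By (\ref{Upper}),
$\sum_{\text{fast}}|U_\iota|_\infty\|\partial_\iota F\|\leq CK\sqrt{\cE/\lambda}$.
The last sum is therefore at most $CK\sqrt{\cE/\lambda}\,wL^2\|F\|$ in absolute
value. The same bound holds for $\langle F,\cG\mathcal{A}_fF\rangle$, because
$\Pi\mathcal{A}_fF=\sum_{\text{fast}}\nabla\cdot(U_\iota\Pi\partial_\iota F)$.

(b) \textit{Slow transport,} by $v=a_t+\sum_{\text{slow}}g_\iota U_\iota$. We
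have $|a_t|_\infty\leq B\tau^{H-1}\leq BK$. By (\ref{Upper}) and (A3), applied
for each $x$,
\begin{equation*}
\|\,|v|f\|\leq CK\Big(B\|f\|+\Big(\sum_{\text{slow}}\|\partial_\iota f\|^2\Big)^{1/2}\Big).
\end{equation*}
We use this with $f=\bar F$ and $f=\nabla\cG F$, noting that
$\sum_{\text{slow}}\|\partial_\iota F\|^2\leq\tau\cE$. Since $v$ does not
depend on the fast variables, the contribution of $v$ to $\dot\Phi$ is
\begin{equation*}
\big\langle F-\bar F,\ \cG\,\nabla\cdot(v\bar F)-v\cdot\nabla\cG F\big\rangle .
\end{equation*}
By (\ref{Poincare}), its absolute value is at most
$C\sqrt{\cE/\lambda}\,wL^2K(B\|F\|+\sqrt{\tau\cE})$.

(c) \textit{Ornstein--Uhlenbeck terms.} The slow modes contribute
$-2\sum_{\text{slow}}\lambda_\iota\langle\partial_\iota F,\cG\partial_\iota F\rangle$,
which is bounded by $CwL\cE$. The operator $\cG$ annihilates the range of the
fast generator. The fast modes therefore contribute only
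$-\sum_{\iota\in S}\lambda_\iota\langle\partial_\iota F,U_\iota P_L\bar F\rangle$,
which is bounded by $C\sqrt{\lambda\cE}\,wL\|F\|$.

(d) \textit{Molecular diffusion} contributes
$\kappa\langle F-\bar F,(\Delta\cG+\cG\Delta)F\rangle$. Since
$\kappa L^2\leq\lambda$, this is bounded by $C\sqrt{\lambda\cE}\,wL\|F\|$.
\end{proof}

\begin{corollary}\label{Summed}
Let $0<\beta<1$, $\kappa\Lambda^{2-2\beta}\geq1$ and $\tau L^{2\beta}\geq1$.
Then every solution satisfies
\begin{equation}
\int_s^t\|P_{\geq L}F_r\|^2dr\leq CBL^{-\beta}\sqrt{\tau+t-s}\;\|F_s\|^2,
\qquad0\leq s<t\leq T. \label{High}
\end{equation}
\end{corollary}

\begin{proof}
Sum Proposition \ref{Single} over the scales $L'\geq L$. Each dyadic block
occurs in at most four of the projections $\tilde P_{AL'}$, and all these
blocks lie above $L$. The first term on the right thus adds up to at most half
of the left-hand side of (\ref{High}), which is finite.
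\end{proof}

\section{Transition Densities}

\subsection{Nash Iteration}

\begin{lemma}\label{Nash}
Let $F$ be a solution, and let $\vartheta,D>0$ and $\Theta\geq t_0>0$. Suppose
that $\|P_{<L}F_t\|^2\leq CL^D$ for all $L$ and $t\leq t_0$. Suppose also that
\begin{equation*}
\int_s^t\|P_{\geq L}F_r\|^2dr\leq\Theta L^{-\vartheta}\|F_s\|^2
\end{equation*}
whenever $0\leq s<t\leq t_0$ and $L^\vartheta\geq\Theta/t_0$. Then
$\|F_{t_0}\|^2\leq C'(\Theta/t_0)^{D/\vartheta}$, where $C'$ depends only on
$C,D,\vartheta$.
\end{lemma}

\begin{proof}
Put $t_j=2^{-j}t_0$ and $y_j=\|F_{t_j}\|^2$. The norm decreases in time, so
$y_j$ is at most the average of $\|F_r\|^2$ over $[t_{j+1},t_j]$. Hence
\begin{equation*}
y_j\leq2^{j+1}(\Theta/t_0)L^{-\vartheta}y_{j+1}+CL^D .
\end{equation*}
Let $q=2^{-1-D/\vartheta}$ and take the smallest $L$ with
$L^\vartheta\geq2^{j+1}\Theta/(qt_0)$. Then
\begin{equation*}
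y_j\leq q\,y_{j+1}+C''(2^j\Theta/t_0)^{D/\vartheta}.
\end{equation*}
The sequence $(y_j)$ is bounded by $\|F_0\|^2$, and $q2^{D/\vartheta}=1/2$.
Iterating gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Fix $T>0$ and take $\tau=\min(T,1)$. We first work with the approximating
equations of Section 2. Let $F$ be a solution whose initial datum is a
probability density. For every $g$, the Fourier coefficients of $F_t(\cdot,g)$
are bounded by $1$, so $\|P_{<L}F_t\|^2\leq CL^{nd}$. By (\ref{High}), Lemma
\ref{Nash} applies with $\vartheta=\beta$, $t_0=\tau/2$ and
$\Theta=CB\sqrt\tau$. It gives
\begin{equation}
\|F_{\tau/2}-1\|^2\leq\|F_{\tau/2}\|^2\leq C(B^2/\tau)^{nd/(2\beta)}. \label{Short}
\end{equation}

Now let $T\geq1$. The solution $F-1$ has mean zero in $x$ for every $g$, so
$P_{\geq1}(F-1)=F-1$. By (\ref{High}) with $L=1$,
\begin{equation}
(t-s)\|F_t-1\|^2\leq CB\sqrt{1+t-s}\;\|F_s-1\|^2. \label{Halving}
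\end{equation}
The norm is thus halved over every interval of length $C'B^2$. Together with
(\ref{Short}) this gives
\begin{equation*}
\|F_{T/2}-1\|^2\leq CB^{nd/\beta}e^{-cT/B^2}.
\end{equation*}

Insert these bounds for $F$ and $\tilde F$ in (\ref{Duality}) and average over
the frozen field. For $T\leq1$ all moments of $B$ are bounded, by
(\ref{Btail}). For $T\geq1$, we have $B\leq1+|b|_\infty$ in cases (I) and
(III). In case (II) we split according to whether $B\leq T^{1/4}$ and use
(\ref{Btail}). In all cases,
\begin{equation*}
\Big|\int f(x)\,\E_xh(Y^1_T,\ldots,Y^n_T)\,dx-1\Big|\leq CT^{-nd/(2\beta)}\exp(-cT^\nu).
\end{equation*}
This passes to the limit in the approximations. By (R4) the expectation is
continuous in $x$, so we may let $f$ tend to a Dirac mass. As $h$ is an
arbitrary smooth probability density, (\ref{MainBound}) follows.

Finally, consider case (III) with $\Lambda=\infty$ and $b$ bounded and
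measurable. By (A5), the partial sums of $\sum V_i\dot X^i$ converge uniformly
on $[0,T]\times\T^d$, almost surely along a subsequence. The mollifications of
$b$ are divergence-free, bounded by $|b|_\infty$, and converge almost
everywhere. For fixed $\kappa$ and given $X$, Girsanov's formula shows that the
law of each particle converges in total variation. The bound is preserved.
\end{proof}

\subsection{Dissipation and Separation}

\begin{proof}[Proof of Corollary \ref{Cor}]
We use Theorem \ref{Main}. The same arguments apply once Theorem \ref{K41} is
proved.

(i) Let $p^\varepsilon$ be a mollification of the conditional law of $Y_t$. The
particles are independent given $X$. So $\E\,p^\varepsilon(y)^n$ is an average
of the density $p^{(n)}_t$ started from $(x,\ldots,x)$. Fatou's lemma and weak
compactness in $L^n$ give the claim. With $n=2$ they also give
\begin{equation}
\E\|p_t(x,\cdot)-1\|_{L^2}^2\leq Ct^{-d/\beta}\exp(-ct^\nu). \label{HS}
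\end{equation}

(ii) For $\theta_0$ of mean zero,
$\|\theta_t\|_{L^2}\leq\|p_t-1\|_{L^2(dx\,dy)}\|\theta_0\|_{L^2}$. Now use
(\ref{HS}).

(iii) All our flows preserve volume, so $p_t$ is doubly stochastic. So is the
symmetric kernel $q(x,x')=\int p_t(x,y)p_t(x',y)\,dy$, and
\begin{equation*}
\|\theta_0\|_{L^2}^2-\|\theta_t\|_{L^2}^2
=\frac12\iint|\theta_0(x)-\theta_0(x')|^2q(x,x')\,dx\,dx'.
\end{equation*}
This is the fluctuation--dissipation relation of \cite{DE}. By (\ref{HS}) and
Fatou's lemma, $\|q\|_{L^2}\leq\|p_t\|_{L^2}^2$ is almost surely bounded along
a subsequence. We may assume that $q$ converges weakly along it to a doubly
stochastic kernel $q_0\in L^2$.

Suppose the dissipation of some continuous $\theta_0$ has lower limit zero.
Then $q_0$ vanishes where $\theta_0(x)\neq\theta_0(x')$, so the operator with
kernel $q_0$ fixes every bounded function of $\theta_0$. This operator is
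compact. Hence these functions span a finite-dimensional space, which forces
$\theta_0$ to be constant.

(iv) Take $n=2$ and $T=\tau=t$. Let $F$ be the forward solution from
$f(x_1-x_2)$, where $f$ is a smooth probability density. The marginal
$\int F_r\,dx_2$ solves the one-point equation with datum $1$, so it equals
$1$. Each partial Fourier coefficient of $F_r$ in $x_2$ is therefore bounded by
$1$, and $\|P_{<L}F_r\|^2\leq CL^d$. Lemma \ref{Nash} now applies with $D=d$
and gives $\|F_t\|^2\leq C(B^2/t)^{d/(2\beta)}$.

Test $F_t$ against a continuous function of $x_1-x_2$ which lies between the
indicators of the balls of radii $rt^{1/(2\beta)}$ and $2rt^{1/(2\beta)}$. By
Cauchy--Schwarz, the result is at most $CB^{d/(2\beta)}r^{d/2}$. Average over
$B$, remove the approximations, and let $f$ tend to a Dirac mass.

(v) Almost surely, $\|p_t(x,\cdot)\|_{L^2}$ is bounded along some sequence
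$\kappa\to0$. Since $u$ is continuous, the conditional laws of $Y$ are tight,
and every limit is carried by solutions of $\dot y=u(s,y)$. The marginal of
such a limit at time $t$ has a density in $L^2$.
\end{proof}

\begin{remark}\label{Prevalence}
Let $z=1$ and $0<\alpha'<\alpha<1/2$. The increments of $\sum V_i\dot X^i$ have
variance at most $C(|t-s|+|x-y|)^{2\alpha}$. Its law is thus a Radon measure on
the space of divergence-free fields in $C^{\alpha'}([0,1]\times\T^d)$. Fix $x$,
$t\in(0,1]$ and a sequence $\kappa\to0$. Properties (iii) and (v) hold almost
surely for \textit{every} translate $b+\sum V_i\dot X^i$. They are therefore
prevalent in this space, in the sense of \cite{HSY}, for each $\alpha'<1/2$.
\end{remark}

\section{The Kolmogorov Scaling}

Throughout this section $d\geq3$, $z=2\alpha<1$ and $b=0$. We take $\tau=1$
whatever the value of $T$. Then no mode is frozen, $B=1$, and all rates are at
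least $1$.

The loss in Proposition \ref{Single} comes from sweeping, that is, from the
term $KL$ in (\ref{PhiDot}). We reduce it by using, at each point, only wave
vectors which are almost orthogonal to the local large-scale velocity.

\subsection{Resonant Modes}

\begin{lemma}\label{Weights}
Let $0<\delta<1/2$. For large $N$ there are smooth functions $c_k\geq0$ on
$\mathbb{R}^d$, indexed by $N\leq|k|<2N$ and even in $k$, such that for all $v$
\begin{equation*}
\sum_kc_k(v)^2\leq CN^{d+\delta},\qquad\sum_kc_k(v)\pi_k\geq cN^dI,\qquad
|\nabla c_k(v)|\leq CN^{2\delta},
\end{equation*}
and $|k\cdot v|\leq CN^{1-\delta}(1+|v|)$ whenever $c_k(v)\neq0$.
\end{lemma}

\begin{proof}
Let $\phi\geq0$ be smooth and compactly supported, with
$\sum_{m\in\mathbb{Z}^d}\phi(\cdot-m)=1$. For each $m$ choose a unit vector
$\omega_m$ parallel to $m$, with any choice for $m=0$. Put
\begin{equation*}
c_k(v)=N^\delta\sum_m\phi(N^\delta v-m)\,\mathbf{1}_{\{|k\cdot\omega_m|\leq N^{1-\delta}\}} .
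\end{equation*}
The part of the annulus where $|k\cdot\omega_m|\leq N^{1-\delta}$ contains of
the order of $N^{d-\delta}$ lattice points. With Jensen's inequality, this
gives the first bound.

Given $\zeta\in\mathbb{R}^d$, there is a unit vector orthogonal to both $\zeta$
and $\omega_m$, because $d\geq3$. A fixed proportion of the above lattice
points make an angle at most $\pi/4$ with it, and these satisfy
$|\pi_k\zeta|^2\geq|\zeta|^2/2$. This gives the second bound. The third is
clear. For the last, note that $v=N^{-\delta}m+O(N^{-\delta})$ on the support
of the $m$th term.
\end{proof}

\subsection{The Improved Estimate}

\begin{proposition}\label{Improved}
There are $\beta_0=\beta_0(\alpha)>0$ and $C$ such that, for every
$\kappa\in(0,1]$ and all large enough $\Lambda$, every solution satisfies
\begin{equation}
\int_s^t\|P_{\geq L}F_r\|^2dr\leq CL^{-\beta_0}\Big(\|F_s\|^2+\int_s^t\|F_r\|^2dr\Big)
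\quad\text{for all }L\text{ and }s<t. \label{HighK}
\end{equation}
\end{proposition}

\begin{proof}
Fix $\delta>0$ with $(2+2/\alpha)\delta\leq\alpha$ and $2\alpha+2\delta\leq1$,
and put $\beta_0=\delta/10$. It suffices to prove (\ref{HighK}) with $P_L$ in
place of $P_{\geq L}$, and for large $L$. If $\kappa L^2\geq L^{2\alpha}$, then
$\|P_LF\|^2\leq L^{-2\alpha}\cE$ and we are done. Only finitely many $L$
remain, and we take $\Lambda$ so large that all modes used below are present.

\underline{Step 1: the functional.} Define $N$ by $L=N^{1-2\delta/5}$, and put
\begin{equation*}
M=N^{2\delta/\alpha},\qquad\lambda=N^{2\alpha},\qquad w=N^{-\alpha},\qquad
\ell=N^{\delta/2}wL .
\end{equation*}
Our choice of $\delta$ gives $N^{2\delta}M\leq N^\alpha\leq L$. The fast modes
are those with $|k_\iota|\geq N$, and $S$ consists of those with
$N\leq|k_\iota|<2N$. We define $\Pi$ and $\bar F$ as before, so that
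(\ref{Poincare}) holds.

Split the slow velocity as $v=\bar u+u'$, where $\bar u$ contains the modes
with $|k_\iota|<M$. Let
\begin{equation*}
\Gamma=1+|\bar u|_\infty+N^\delta|u'|_\infty,\qquad\mathcal{N}^2=\|F\|^2+\cE .
\end{equation*}
The field $N^\delta u'=M^{\alpha/2}u'$ has Fourier coefficients of variance at
most $C|k|^{-d-\alpha}$. By (A5), $\E e^{c\Gamma^2}\leq C$, and (A4) gives
\begin{equation}
\|\Gamma F\|\leq C\mathcal{N}. \label{Gamma}
\end{equation}
By Bernstein's inequality and Lemma \ref{Weights}, the spatial gradients of
$\bar u$ and of $c_k(\bar u)$ are bounded by $CN^\alpha\Gamma$.

Let $Q$ be a smooth Fourier multiplier as in (A6). Define
\begin{equation*}
\tilde U_\iota(x)=c_{k_\iota}(\bar u(x))\,U_\iota(x),\qquad
\cG=\sum_{\iota\in S}g_\iota\tilde U_\iota Q^2\Pi,\qquad\Phi=\langle F,\cG F\rangle .
\end{equation*}
For fixed slow variables, Lemma \ref{Weights} gives the operator bounds
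\begin{equation}
\|\cG\|\leq C\ell,\qquad\|\nabla\cG\|\leq C\ell(N+N^\alpha\Gamma),\qquad
\sum_{\text{slow}}\lambda_\iota\|[\partial_\iota,\cG]\|^2\leq C\ell^2N^{2\alpha}. \label{Gbounds}
\end{equation}
For the last one, only the modes with $|k_\iota|<M$ contribute. For these,
$\lambda_\iota\leq M^{2\alpha}$ and
$\|[\partial_\iota,\cG]\|\leq CN^{2\delta}|U_\iota|_\infty wL$.

\underline{Step 2: the error terms.} We claim that
\begin{equation}
|\dot\Phi-I|\leq C\ell N^{1-\alpha-\delta}\mathcal{N}^2,\qquad
I=-\sum_{\iota\in S}\langle\bar F,U_\iota\tilde U_\iota Q^2\bar F\rangle . \label{PhiDotK}
\end{equation}
Note that $N^{\alpha+\delta}\leq N^{1-\alpha-\delta}$. We follow Step 4 in the
proof of Proposition \ref{Single}.

(a) The same integration by parts produces $I$. We now have
$\sum_{\text{fast}}|U_\iota|_\infty\|\partial_\iota F\|\leq CN^{-2\alpha}\sqrt{\cE}$.
By (\ref{Gamma}) and (\ref{Gbounds}), the two remaining terms of the fast
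transport are bounded by $C\ell N^{1-2\alpha}\mathcal{N}^2$. This suffices,
since $\delta\leq\alpha$.

(b) The slow transport contributes
$-\langle F-\bar F,[v\cdot\nabla,\cG]F\rangle$. We show that, for fixed slow
variables,
\begin{equation}
\|[v\cdot\nabla,\cG]\|\leq C\ell\,(N^{1-\delta}\Gamma+N^\alpha\Gamma^2). \label{Sweep}
\end{equation}
For $u'$, bound the two products separately, using
$|u'|_\infty\leq N^{-\delta}\Gamma$, (\ref{Gbounds}) and
$u'\cdot\nabla f=\nabla\cdot(u'f)$. For $\bar u$, write
\begin{equation*}
[\bar u\cdot\nabla,\cG]=\sum_{\iota\in S}g_\iota
\big([\bar u,\tilde U_\iota]Q^2+\tilde U_\iota[\bar u\cdot\nabla,Q^2]\big)\Pi .
\end{equation*}
By (A6), $[\bar u\cdot\nabla,Q^2]$ has norm at most $CN^\alpha\Gamma$, and its
range has frequencies at most $CL$. With $c=c_{k_\iota}(\bar u)$, the Lie
bracket is
\begin{equation*}
[\bar u,\tilde U_\iota]=c\,(\bar u\cdot\nabla)U_\iota+(\bar u\cdot\nabla c)\,U_\iota
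-c\,(U_\iota\cdot\nabla)\bar u .
\end{equation*}
In the first term, the derivative produces the factor $k_\iota\cdot\bar u$.
This is at most $CN^{1-\delta}\Gamma$ wherever $c\neq0$. The other two terms
contribute at most $C\ell N^\alpha\Gamma^2$. This proves (\ref{Sweep}). The
slow transport is therefore bounded by
\begin{equation*}
C\ell\big(N^{1-\delta}\|F-\bar F\|\,\|\Gamma F\|+N^\alpha\|\Gamma F\|^2\big)
\leq C\ell N^{1-\alpha-\delta}\mathcal{N}^2 .
\end{equation*}

(c) The slow Ornstein--Uhlenbeck terms equal
\begin{equation*}
-\sum_{\text{slow}}\lambda_\iota\big\langle\partial_\iota F,\partial_\iota(\cG+\cG^*)F\big\rangle .
\end{equation*}
By (\ref{Gbounds}) they are bounded by $C\ell N^\alpha\mathcal{N}^2$. The fast
ones are bounded, as before, by
$C\ell\sqrt{\lambda\cE}\,\|F\|\leq C\ell N^\alpha\mathcal{N}^2$.

(d) Molecular diffusion contributes
$-\kappa\langle\nabla F,\nabla\cG F\rangle+\kappa\langle F,\cG\Delta F\rangle$.
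This is bounded by $C\ell\sqrt\kappa\,N\mathcal{N}^2$, and
$\sqrt\kappa\,N\leq L^{\alpha-1}N\leq N^{\alpha+\delta}$.

\underline{Step 3: the main term.} Put $\varphi=Q^2\bar F$. Then
\begin{equation*}
\sum_{\iota\in S}U_\iota\tilde U_\iota\varphi
=\sum_l\nabla_l\cdot\big(G(x_l,x_l)\nabla_l\varphi\big)
+\sum_{l\neq l'}G(x_l,x_{l'}):\nabla_l\nabla_{l'}\varphi,
\end{equation*}
where
\begin{equation*}
G(x,y)=\sigma^2\sum_kc_k(\bar u(y))\,|k|^{-d-2\alpha}\pi_k\cos\big(k\cdot(x-y)\big).
\end{equation*}
By Lemma \ref{Weights}, the matrix $G(x,x)$ is bounded below by $cw^2$ times
the identity, and its gradient is at most $CN^\alpha\Gamma w^2$. We move one
factor $Q$ across it, using (A6). The first sum then contributes to $I$ at
least
\begin{equation*}
cw^2\|\nabla Q\bar F\|^2-CN^\alpha w^2L\,\|\Gamma F\|\,\|F\| .
\end{equation*}
Also $\|G(\cdot,y)\|_{L^2}\leq Cw^2N^{(\delta-d)/2}$. By (\ref{Cross}), and
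since $d\geq3$, the second sum has norm at most
\begin{equation*}
Cw^2L^2N^{\delta/2}(L/N)^{d/2}\|F\|\leq Cw^2L^2N^{-\delta/10}\|F\| .
\end{equation*}
As $N^\alpha/L\leq N^{-\delta/10}$, we obtain
\begin{equation*}
I\geq w^2L^2\big(c\|P_L\bar F\|^2-CN^{-\delta/10}\mathcal{N}^2\big).
\end{equation*}

\underline{Step 4: conclusion.} We have
\begin{equation*}
\frac{\ell N^{1-\alpha-\delta}}{w^2L^2}=\frac{N^{1-\delta/2}}{L}=N^{-\delta/10}.
\end{equation*}
Combining Step 3 with (\ref{PhiDotK}) and (\ref{Poincare}) gives
\begin{equation*}
\|P_LF\|^2\leq\frac{\dot\Phi}{c\,w^2L^2}+CN^{-\delta/10}\mathcal{N}^2 .
\end{equation*}
Finally, $|\Phi|/(w^2L^2)\leq CN^{-\delta/10}\|F\|^2$. Integrate in time and
use (\ref{Energy2}) and $N\geq L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{K41}]
Take $\Lambda$ finite and large. By (\ref{HighK}), Lemma \ref{Nash} applies
with $\vartheta=\beta_0$, $t_0=\min(T,1)/2$ and a constant $\Theta$. It gives
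\begin{equation*}
\|F_{t_0}\|^2\leq Ct_0^{-D/\beta_0},
\end{equation*}
where $D=nd$ in general and $D=d$ in the situation of Corollary \ref{Cor}(iv).
This is the required short-time bound, with $\beta'=\beta_0/2$.

For long times, let $F$ be a solution of mean zero in $x$. Choose $L_0$ so that
the factor $CL_0^{-\beta_0}$ in (\ref{HighK}) is at most $1/4$. For the
finitely many $L<L_0$, use Proposition \ref{Single}, which is valid for
$\beta=0$. Adding these estimates gives
\begin{equation*}
\int_s^t\|F_r\|^2dr\leq\frac34\int_s^t\|F_r\|^2dr+C\sqrt{1+t-s}\;\|F_s\|^2 .
\end{equation*}
So (\ref{Halving}) holds with $B=1$. The rest of the proof of Theorem
\ref{Main}, including the limit $\Lambda\to\infty$, is unchanged.
\end{proof}

\section{Appendix I: Gaussian Rough Paths}

We recall the results used in Section 2. All Gaussian processes here are
continuous and centered on $[0,T]$, with finitely many independent components.
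Their covariances have finite two-dimensional $\rho$-variation, with $\rho<2$,
and lifts converge in $p$-variation for $p>2\rho$. The first three statements
are from \cite{FV07}; see also \cite[Chapter 15]{FV10}.

\begin{enumerate}
\item[(R1)] The lifts of the piecewise linear approximations $X^D$ converge in
probability, as the mesh tends to zero, to the natural lift of $X$. The
covariance of $(X,X^D)$ has $\rho$-variation bounded uniformly in $D$.

\item[(R2)] Let $(X,X^m)$ be jointly Gaussian, with independent pairs of
components and covariances of uniformly bounded $\rho$-variation. If
$\sup_t\E|X_t-X^m_t|^2\to0$, the natural lifts converge in probability.

\item[(R3)] Suppose the covariances of $X^m$ converge pointwise to that of $X$,
and their $\rho$-variations are dominated by a single 2D control. Then the
natural lifts converge in law.

\item[(R4)] For smooth vector fields and drift on the torus, the solution of a
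rough differential equation is continuous in the starting point and in the
driving rough path \cite{Ly}. For a continuous semimartingale, with the lift
obtained from piecewise linear approximations, it is the Stratonovich solution
\cite[Chapters 14 and 17]{FV10}.
\end{enumerate}

\section{Appendix II: Some Standard Inequalities}

The constants in (A1)--(A4) do not depend on the number of Gaussian variables.

\begin{enumerate}
\item[(A1)] (Poincar\'e) If $\Pi$ integrates out the variables in a set $S$,
then $\|f-\Pi f\|^2\leq\sum_{\iota\in S}\|\partial_\iota f\|^2$.

\item[(A2)] (Divergence) We have
$\|\sum_{\iota\in S}\partial_\iota^*\chi_\iota\|^2\leq
\sum_{\iota\in S}\|\chi_\iota\|^2+\sum_{\iota,\iota'\in S}\|\partial_{\iota'}\chi_\iota\|^2$.
This follows from $[\partial_{\iota'},\partial_\iota^*]=\delta_{\iota\iota'}$.

\item[(A3)] Let $g_0$ be a linear combination of the $g_\iota$ with unit
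variance, and $\partial_0$ the derivative in that direction. Then
$\|g_0f\|\leq\|f\|+2\|\partial_0f\|$, because
$\|g_0f\|^2=\|f\|^2+2\langle g_0f,\partial_0f\rangle$.

\item[(A4)] If $\Gamma=\Gamma(g)$ satisfies $\E e^{c\Gamma^2}\leq C$, then
$c\|\Gamma f\|^2\leq\|f\|^2\log C+2\sum_\iota\|\partial_\iota f\|^2$. This is
the entropy inequality combined with the logarithmic Sobolev inequality
\cite{Gr}.

\item[(A5)] Let a centered Gaussian field on $[0,1]\times\T^d$ have variance at
most $C$, and increments of variance at most $C(|t-s|+|x-y|)^\varepsilon$. Then
its supremum norm $\Xi$ satisfies $\E e^{c\,\Xi^2}\leq2$, with
$c=c(C,\varepsilon,d)>0$. This follows from Dudley's bound and Gaussian
concentration.

\item[(A6)] Let $Q$ be the multiplier $\chi(|\xi|/L)$, where $\chi$ is smooth,
takes values in $[0,1]$, equals $1$ on $[1,2]$ and is supported in $[1/2,4]$.
For a Lipschitz function $h$, the operators $\nabla[h,Q]$ and $[h,Q]\nabla$
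have norm at most $C|\nabla h|_\infty$ on $L^2$, and likewise for $Q^2$.
Indeed, the convolution kernel $q$ of $Q$ satisfies
$\int(|q|+|x|\,|\nabla q|)\,dx\leq C$ uniformly in $L$.
\end{enumerate}

\end{document}
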